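\documentclass[10pt, oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\bL}{{\mathbf L}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Hb}{\overline{H}}
\DeclareMathOperator{\sign}{sign}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{The Singer conjecture in degree one for hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the first $\ell^2$-Betti number of a word hyperbolic group $G$ vanishes whenever $H^1(G;\Z G)=H^2(G;\Z G)=0$. This settles the Singer conjecture in degree one for closed aspherical manifolds with hyperbolic fundamental group, and the whole conjecture for such manifolds in dimension four. Closed manifolds of negative curvature are included, with no pinching assumption.

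The main step is an approximation theorem. On a hyperbolic graph, the functions that extend continuously to the boundary are dense among the functions with $p$-summable gradient, for every $p\in[1,\infty)$. The approximations minimize a cost over discrete paths, following a method of Eriksson-Bique for Sobolev spaces on metric spaces.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the Singer conjecture, which predicts that the $L^2$-Betti numbers $b_k^{(2)}(\widetilde M)$ of a closed aspherical $n$-manifold $M$ vanish for $k\neq n/2$. It began as a question of Dodziuk and Singer on $L^2$ harmonic forms in negative curvature; see \cite{dod79} and \cite[Chapter 11]{luck}. We treat the degree $k=1$ when the fundamental group is word hyperbolic. In dimension four this is the only degree that has to be treated.

In degree one the problem has an elementary description. Let $X$ be a connected, locally finite graph with vertex set $V$ and edge set $E$. For $f:V\to\R$ and an edge $e$ with endpoints $x,y$, write $|df|(e)=|f(x)-f(y)|$. Let $D^p(X)$ be the space of functions with $|df|\in\ell^p(E)$, equipped with the seminorm $\|df\|_p$. If $X$ is a Cayley graph of a finitely generated group $G$, the \emph{reduced $\ell^p$-cohomology} $\Hb^1_p(G)$ is the quotient of $D^p(X)$ by the closure of the finitely supported functions. This closure contains the constants. The von Neumann dimension of $\Hb^1_2(G)$ is the first $\ell^2$-Betti number $b_1^{(2)}(G)$.

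\begin{theorem}\label{thm:main}
Let $G$ be an infinite word hyperbolic group with $H^1(G;\Z G)=H^2(G;\Z G)=0$. Then $\Hb^1_p(G)=0$ for every $p\in[1,2]$. In particular, $b_1^{(2)}(G)=0$.
\end{theorem}

The hypothesis says that the Gromov boundary of $G$ is connected and has trivial first \v{C}ech cohomology. It holds for every hyperbolic Poincar\'e duality group of dimension at least three.

\begin{corollary}\label{cor:singer}
Let $M$ be a closed aspherical manifold of dimension $n\geq 3$ whose fundamental group is word hyperbolic. Then the following hold.
\begin{enumerate}
\item We have $b_1^{(2)}(\widetilde M)=b_{n-1}^{(2)}(\widetilde M)=0$.
\item If $n=4$, the Singer conjecture holds for $M$, and $\chi(M)=b_2^{(2)}(\widetilde M)\geq 0$. If $M$ is also oriented, then $\chi(M)\geq|\sign(M)|$.
\item If $M$ is Riemannian, then $\widetilde M$ carries no nonzero $L^2$ harmonic $1$-form.
\end{enumerate}
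In particular, these conclusions apply to all closed manifolds of negative sectional curvature.
\end{corollary}

The inequality $\chi(M)\geq0$ is the Hopf--Thurston sign conjecture for this class of $4$-manifolds.

Earlier cases of the Singer conjecture rely on additional structure. They include locally symmetric spaces \cite{borel}, sufficiently pinched negative curvature \cite{dx,jx}, K\"ahler hyperbolic manifolds \cite{gro91}, $3$-manifolds (by \cite{ll} and geometrization), and the $4$-manifolds associated with Coxeter groups \cite{do,os}. To our knowledge, degree one was open for closed negatively curved manifolds in every dimension $n\geq4$. Curvature alone does not decide the question, since Anderson \cite{and} constructed simply connected manifolds of pinched negative curvature with $L^2$ harmonic forms outside the middle degree. A proof therefore has to use the cocompact group action.

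\begin{remark}
Neither cohomological assumption in Theorem \ref{thm:main} can be dropped, as nonabelian free groups and hyperbolic surface groups show. The range of exponents is sharp as well: the fundamental group of a closed hyperbolic $3$-manifold has $\Hb^1_p\neq0$ for all $p>2$; see \cite{bp}.
\end{remark}

Our argument is topological and takes place on the boundary. The obstacle to such an argument is that a function of finite energy has boundary values only almost everywhere. The next theorem removes this obstacle. We write $\Xb=V\cup\partial X$ for the Gromov compactification.

\begin{theorem}\label{thm:density}
Let $X$ be an infinite, connected, locally finite, Gromov hyperbolic graph and let $p\in[1,\infty)$. For every $f\in D^p(X)$ and $\epsilon>0$ there is a function $\tilde f\in D^p(X)$ which extends continuously to $\Xb$ and satisfies $\|d(f-\tilde f)\|_p\leq\epsilon$.
\end{theorem}

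The classes with continuous representatives form the \emph{continuous $\ell^p$-cohomology} studied by Bourdon and Kleiner \cite{bk15}. Theorem \ref{thm:density} shows that it detects all of $\Hb^1_p$.

\begin{corollary}\label{cor:cont}
Let $X$ be a Cayley graph of an infinite hyperbolic group $G$ and let $p\in[1,\infty)$. If every function in $D^p(X)\cap C(\Xb)$ is constant on $\partial X$, then $\Hb^1_p(G)=0$.
\end{corollary}

\subsection{Approximation scheme}
The usual way to regularize a function is to average it against a partition of unity. This works for large $p$, where Lipschitz functions on the boundary have extensions of finite energy \cite{bp}. Below the conformal dimension of the boundary, continuous functions of finite energy do not separate points \cite{bk15}, so fine partitions of unity do not exist. For manifolds of dimension at least four, $p=2$ lies in this range.

A method that needs no partition of unity was introduced by Eriksson-Bique \cite{eb}, to prove the density in energy of Lipschitz functions on complete metric measure spaces. It approximates $f$ by a truncation of
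\[
x\mapsto\inf\Big\{f(x_0)+\sum_{l} g(x_l)\,d(x_l,x_{l+1})\Big\},
\]
where the infimum runs over discrete paths of small mesh from a set $A$ to $x$. The formula itself gives the regularity and the gradient bound. What must be proved is that discrete paths offer no shortcuts. This is done by contradiction: a sequence of shortcuts converges to a curve which violates the upper gradient inequality. To obtain such a limit, $g$ is enlarged by a penalty of small norm which blows up outside an exhaustion by compact sets.

We use the same three ingredients: the formula, the penalty and the limiting argument. Our discrete paths may \emph{walk} along edges, paying a weight $\rho\geq|df|$. They may also \emph{jump} between any two vertices, at the cost
\[
2^{-i}+L_i\,\sigma(x,y),
\]
where $\sigma$ is a metric on $\Xb$ and $i\geq1$ is the order of the jump. The jumps make the resulting function continuous on $\Xb$. Two points are specific to this setting.
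\begin{enumerate}
\item The orders are introduced one at a time. The fee $2^{-i}$ then bounds the number of jumps in a shortcut, and a limit can be taken as $L_i\to\infty$.
\item In the limit, two walks may meet only at a point of $\partial X$. We show that both of them pass close, in the $\rho$-metric, to the geodesic ray to this point. They can therefore be joined inside the graph at small cost.
\end{enumerate}
A related scale-by-scale construction of continuous Sobolev functions from discrete paths appears in \cite{ebpc}. For a recent Euclidean result connecting continuous Sobolev functions with families of paths, see \cite{nta}.

To deduce Theorem \ref{thm:main}, we identify the boundary points that continuous functions of finite $2$-energy cannot separate. This relation comes from \cite{bk13,bk15}. A pair of such functions sweeps out very little area near infinity, an observation similar in spirit to Gromov's cup product argument for K\"ahler groups \cite{gro89}. Under our hypothesis it forces the quotient to be a dendrite. We then follow the strategy of Bowditch and Levitt for the cut point problem \cite{bow99,levitt}, which turns an action on a dendrite into a splitting of the group. The hypothesis excludes such a splitting.

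\subsection{Further questions}
We do not prove the Singer conjecture in general. It is natural to ask whether Theorem \ref{thm:main} holds for all finitely presented groups. This would give the conjecture for all closed aspherical $4$-manifolds. What is missing is a locally connected boundary on which Theorem \ref{thm:density} holds. Our method also says nothing about the degrees $2\leq k\leq n-2$, because the approximation relies on the order structure of functions.

\vskip.3cm
\noindent\textbf{Outline:} Section \ref{sec:approx} defines the approximating function, proves a compactness result for discrete paths, and ends with the proofs of Theorem \ref{thm:density} and Corollary \ref{cor:cont}. Section \ref{sec:vanish} lists the results we need on hyperbolic groups and trees, studies the quotient of the boundary, and proves Theorem \ref{thm:main} and Corollary \ref{cor:singer}.

\section{Proof of Approximation}\label{sec:approx}

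\subsection{Preliminaries}
In this section $X$ and $p$ are as in Theorem \ref{thm:density}. Let $d$ be the graph distance and fix a vertex $o$. Put $|x|=d(o,x)$ and $(x|y)=\frac12(|x|+|y|-d(x,y))$. For an edge $e$, let $|e|$ be the smaller of the values of $|\cdot|$ at its endpoints.

A \emph{weight} is a function $\rho:E\to[0,\infty)$. For an edge path $\gamma$, let $\rho(\gamma)$ be the sum of the weights of its edges. Let $d_\rho(x,y)$ be the infimum of $\rho(\gamma)$ over edge paths from $x$ to $y$. If $\rho\in\ell^p(E)$, its tails
\[
\tau_\rho(n)=\Big(\sum_{|e|\geq n}\rho(e)^p\Big)^{1/p}
\]
tend to zero as $n\to\infty$.

Let $\sigma$ be the metric $d_\rho$ for the weight $\rho(e)=\lambda^{|e|}$, where $\lambda\in(0,1)$. We use the following standard fact; see \cite[Chapter 4]{bhk}. If $\lambda$ is close enough to $1$, then the completion of $(V,\sigma)$ is the compact space $\Xb$, and there is a constant $C_0$ with
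\[
C_0^{-1}\lambda^{(x|y)}\leq\sigma(x,y)\leq C_0\lambda^{(x|y)}\qquad\text{for distinct } x,y\in V.
\]
We fix such a $\lambda$. If $|x|=|y|=n$, then $d(x,y)=2(n-(x|y))$. Hence for each $K>0$ there is an integer $N(K)$, independent of $n$, such that
\begin{equation}\label{eq:close}
|x|=|y|=n\ \text{ and }\ \sigma(x,y)\leq K\lambda^n\quad\Longrightarrow\quad d(x,y)\leq N(K).
\end{equation}

For each $z\in\Xb$ we fix a geodesic segment or ray from $o$ to $z$, and denote by $z[n]$ its vertex at distance $n$ from $o$. If $z\in V$ and $n>|z|$, we put $z[n]=z$. With $\kappa=(1-\lambda)^{-1}$ we have
\begin{equation}\label{eq:floyd}
\sigma(z[n],z)\leq\kappa\lambda^n,\qquad\text{and}\qquad \sigma(x,z)\geq\lambda^{|x|}\ \text{ for } x\in V,\ z\in\Xb\setminus\{x\}.
\end{equation}
The first bound follows by summing along the geodesic. The second holds because every edge at $x$ has $|e|\leq|x|$. In particular, vertices are isolated points of $\Xb$.

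\subsection{Approximating function}
Let $\rho$ be a weight and let $\bL=(L_1,L_2,\dots)$ be a sequence of positive numbers, which may be empty, finite or infinite. A \emph{discrete path} is a finite sequence of vertices in which each step, from $x$ to $y$ say, is labelled in one of two ways:
\begin{itemize}
\item as a \emph{walk}, with cost $d_\rho(x,y)$; or
\item as a \emph{jump of order $i$}, where $L_i$ is an entry of $\bL$, with cost $2^{-i}+L_i\sigma(x,y)$.
\end{itemize}
The cost of the path is the sum of the costs of its steps. Let $D_{\rho,\bL}(x,y)$ be the infimum of the costs of discrete paths from $x$ to $y$. This is a pseudometric on $V$.

Given $f:V\to\R$ and a nonempty finite set $A\subset V$, the \emph{approximating function} with data $(f,A,\rho,\bL)$ is
\[
\tilde f(x)=\min_{a\in A}\big\{f(a)+D_{\rho,\bL}(a,x)\big\}.
\]

\begin{lemma}\label{lem:approx}
The approximating function has the following properties.
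\begin{enumerate}
\item[A)] $|d\tilde f|\leq\rho$ on $E$.
\item[B)] If $\bL$ is infinite, then $\tilde f$ extends continuously to $\Xb$.
\item[C)] If $\eta>0$ and $f(b)-f(a)\leq D_{\rho,\bL}(a,b)+\eta$ for all $a,b\in A$, then $f-\eta\leq\tilde f\leq f$ on $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
The triangle inequality gives $|\tilde f(x)-\tilde f(y)|\leq D_{\rho,\bL}(x,y)$ for all $x,y\in V$.

A) If $e$ joins $x$ and $y$, a single walk shows that $D_{\rho,\bL}(x,y)\leq\rho(e)$.

B) A single jump shows that $|\tilde f(x)-\tilde f(y)|\leq 2^{-i}+L_i\sigma(x,y)$ for every $i$. So $\tilde f$ is uniformly continuous for $\sigma$, and it extends to the completion.

C) Let $b\in A$. The choice $a=b$ gives $\tilde f(b)\leq f(b)$. By assumption, each term in the minimum is at least $f(b)-\eta$.
\end{proof}

\subsection{A compactness result for discrete paths}
Let $\rho\in\ell^p(E)$ be a weight. A \emph{penalization} of $\rho$ is a weight
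\[
\rho'(e)=h(|e|)\rho(e),
\]
where $h:\N\cup\{0\}\to[1,\infty)$ is nondecreasing and $h(n)\to\infty$. For every $\eta>0$ there is a penalization with $\|\rho'-\rho\|_p\leq\eta$. Indeed, choose $n_1<n_2<\cdots$ with $\tau_\rho(n_k)\leq 2^{-k}\eta$, and put $h=1+\sum_k 1_{[n_k,\infty)}$.

The first lemma is the only place in this section where the geometry of $X$ is used. It is a version of the familiar principle that connected sets have large capacity.

\begin{lemma}\label{lem:ray}
There are constants $C$ and $N$, depending only on $\lambda$, $C_0$ and $p$, with the following property. Let $\rho\in\ell^p(E)$ be a weight with penalization $\rho'$, let $\xi\in\partial X$, and let $n\geq1$. Suppose that $\gamma$ is an edge path from $x$ to $y$, where $\sigma(x,\xi)<\lambda^n/2$ and $\sigma(y,\xi)\geq\lambda^n$. Then
\[
d_\rho(x,\xi[n])\leq\frac{\rho'(\gamma)}{h(n)}+C\tau_\rho(n-N).
\]
\end{lemma}

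\begin{proof}
Put $\varphi=\sigma(\cdot,\xi)$ and $I=(\lambda^n/2,\lambda^n)$. For $s\in I$, let $z_s$ be the first vertex of $\gamma$ with $\varphi(z_s)\geq s$. Then $z_s\neq x$. Every earlier vertex $v$ of $\gamma$ has $\varphi(v)<\lambda^n$, so $|v|>n$ by \eqref{eq:floyd}. It follows that $|z_s|\geq n$, and that all edges of $\gamma$ before $z_s$ have $|e|\geq n$. Therefore
\begin{equation}\label{eq:part1}
d_\rho(x,z_s)\leq\rho'(\gamma)/h(n).
\end{equation}

The edge by which $\gamma$ arrives at $z_s$ has $|e|\geq|z_s|-1$. Hence $s\leq\varphi(z_s)\leq s+\lambda^{|z_s|-1}$. With $\beta=\kappa+\lambda^{-1}$, this and \eqref{eq:floyd} give
\begin{equation}\label{eq:phi}
|\varphi(z_s[m])-s|\leq\beta\lambda^m\qquad\text{for } n\leq m\leq|z_s|.
\end{equation}

Let $\alpha_s$ be the part of the chosen geodesic that runs from $z_s[n]$ to $z_s$. Choose $s$ uniformly at random in $I$, and let $\theta(e)$ be the probability that $\alpha_s$ contains $e$. For each $m\geq n$, the path $\alpha_s$ contains at most one edge with $|e|=m$, so $\sum_{|e|=m}\theta(e)\leq1$. If it contains $e$, then $z_s[m]$ is the endpoint of $e$ nearer to $o$. By \eqref{eq:phi}, $s$ then lies in an interval of length $2\beta\lambda^m$ determined by $e$. Thus $\theta(e)\leq4\beta\lambda^{m-n}$, and H\"older's inequality gives
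\[
\sum_{|e|=m}\theta(e)\rho(e)\leq\Big(\sum_{|e|=m}\theta(e)\rho(e)^p\Big)^{1/p}\leq(4\beta\lambda^{m-n})^{1/p}\,\tau_\rho(n).
\]
Summing over $m\geq n$ shows that the mean of $\rho(\alpha_s)$ is at most $C_1\tau_\rho(n)$, where $C_1=(4\beta)^{1/p}/(1-\lambda^{1/p})$. We may therefore fix $s\in I$ with
\begin{equation}\label{eq:part2}
d_\rho(z_s,z_s[n])\leq C_1\tau_\rho(n).
\end{equation}

Finally, \eqref{eq:floyd} and \eqref{eq:phi} give $\sigma(z_s[n],\xi[n])\leq(1+\beta+\kappa)\lambda^n$. By \eqref{eq:close}, these two vertices are joined by a path with at most $N=N(1+\beta+\kappa)$ edges. Each of its edges has $|e|\geq n-N$, and hence $\rho(e)\leq\tau_\rho(n-N)$. So
\begin{equation}\label{eq:part3}
d_\rho(z_s[n],\xi[n])\leq N\tau_\rho(n-N).
\end{equation}
Adding \eqref{eq:part1}, \eqref{eq:part2} and \eqref{eq:part3} proves the lemma with $C=C_1+N$.
\end{proof}

This yields a lower semicontinuity property for the cost of a walk.

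\begin{lemma}\label{lem:lsc}
Let $\rho\in\ell^p(E)$ be a weight with penalization $\rho'$. If $x_j,y_j\in V$ converge in $\Xb$ to $x$ and $y$, respectively, then
\[
\limsup_{n\to\infty}d_\rho(x[n],y[n])\leq\liminf_{j\to\infty}d_{\rho'}(x_j,y_j).
\]
\end{lemma}

\begin{proof}
If $x=y$, the left side is zero, so assume $x\neq y$. After passing to a subsequence, we may assume that $d_{\rho'}(x_j,y_j)\to\ell<\infty$, and that there are edge paths $\gamma_j$ from $x_j$ to $y_j$ with $\rho'(\gamma_j)\leq\ell+1$. Put
\[
\epsilon_n=\frac{\ell+1}{h(n)}+C\tau_\rho(n-N),
\]
so that $\epsilon_n\to0$. Fix $n$ so large that $\lambda^n<\sigma(x,y)$, and that $x[n]=x$ if $x\in V$ and $y[n]=y$ if $y\in V$.

We claim that $d_\rho(x_j,x[n])\leq\epsilon_n$ for all large $j$. If $x\in V$, then $x_j=x=x[n]$ for large $j$. If $x\in\partial X$, then $\sigma(x_j,x)<\lambda^n/2$ and $\sigma(y_j,x)\geq\lambda^n$ for large $j$, and Lemma \ref{lem:ray} applies to $\gamma_j$. In the same way, $d_\rho(y_j,y[n])\leq\epsilon_n$ for large $j$.

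Since $d_\rho\leq d_{\rho'}$, the triangle inequality gives $d_\rho(x[n],y[n])\leq\ell+2\epsilon_n$. Now let $n\to\infty$.
\end{proof}

We can now show that a new order of jumps creates almost no shortcuts, provided that the weight is penalized and the new constant is large.

\begin{lemma}\label{lem:compact}
Let $\rho\in\ell^p(E)$ be a weight with penalization $\rho'$. Let $\bL=(L_1,\dots,L_k)$, where $k\geq0$, and write $(\bL,L)=(L_1,\dots,L_k,L)$. Then for all $a,b\in V$,
\[
\lim_{L\to\infty}D_{\rho',(\bL,L)}(a,b)\geq D_{\rho,\bL}(a,b).
\]
\end{lemma}

\begin{proof}
The quantity on the left is nondecreasing in $L$ and is at most $d_{\rho'}(a,b)$. So it has a finite limit $\ell$. For each $j\geq1$, choose a discrete path $P^j$ from $a$ to $b$ whose cost for the data $\rho'$ and $(\bL,j)$ is at most $\ell+1/j$.

Every jump costs at least $2^{-k-1}$, so $P^j$ has at most $2^{k+1}(\ell+1)$ jumps. We merge consecutive walks and insert trivial walks, neither of which increases the cost. After passing to a subsequence, we can then write
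\[
P^j=(x_0^j,y_0^j,x_1^j,y_1^j,\dots,x_m^j,y_m^j),\qquad x_0^j=a,\quad y_m^j=b.
\]
Here the step from $x_l^j$ to $y_l^j$ is a walk, the step from $y_{l-1}^j$ to $x_l^j$ is a jump of order $i_l$, and neither $m$ nor the orders $i_l$ depend on $j$. Since $\Xb$ is compact, we may also assume that $x_l^j\to x_l$ and $y_l^j\to y_l$ in $\Xb$, and that the cost of each step converges. The limits of these costs add up to at most $\ell$.

For $n\geq\max\{|a|,|b|\}$, consider the sequence
\[
Q^n=(x_0[n],y_0[n],x_1[n],y_1[n],\dots,x_m[n],y_m[n]),
\]
which runs from $a$ to $b$. We give its steps the same labels and estimate them for the data $\rho$ and $\bL$.
\begin{enumerate}
\item \textbf{Jumps of order $k+1$:} Here $j\,\sigma(y_{l-1}^j,x_l^j)\leq\ell+1$, so $y_{l-1}=x_l$. Thus $y_{l-1}[n]=x_l[n]$, and we delete this step from $Q^n$.
\item \textbf{Jumps of order at most $k$:} By \eqref{eq:floyd}, the cost of this step in $Q^n$ tends to $2^{-i_l}+L_{i_l}\sigma(y_{l-1},x_l)$. This is also the limit of its cost in $P^j$.
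\item \textbf{Walks:} By Lemma \ref{lem:lsc}, the upper limit of the cost of this step in $Q^n$ is at most the limit of its cost in $P^j$.
\end{enumerate}
After the deletions, $Q^n$ is a discrete path for the data $\rho$ and $\bL$, and the upper limit of its cost is at most $\ell$. Hence $D_{\rho,\bL}(a,b)\leq\ell$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:density}}

\begin{proof}[Proof of Theorem \ref{thm:density}]
Let $f\in D^p(X)$ and $\epsilon>0$.

\vskip.3cm
\noindent\textbf{Choice of $A$ and $\eta$:} Choose a nonempty finite set $A\subset V$ such that the set $E_A$ of edges with both endpoints in $A$ satisfies $\|df\|_{\ell^p(E\setminus E_A)}\leq\epsilon/4$. Then choose $\eta>0$ with $\eta\,(1+\#E_A)\leq\epsilon/2$.

\vskip.3cm
\noindent\textbf{Choice of $\rho$ and $\bL$:} We construct weights $\rho_k\in\ell^p(E)$ and sequences $\bL_k=(L_1,\dots,L_k)$ such that
\begin{equation}\label{eq:induction}
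f(b)-f(a)<D_{\rho_k,\bL_k}(a,b)+\eta\qquad\text{for all } a,b\in A.
\end{equation}
For $k=0$, take $\rho_0=|df|$. There are no jumps, and $f(b)-f(a)\leq d_{\rho_0}(a,b)$, so \eqref{eq:induction} holds.

Given $\rho_k$ and $\bL_k$, let $\rho_{k+1}$ be a penalization of $\rho_k$ with $\|\rho_{k+1}-\rho_k\|_p\leq2^{-k-1}\eta$. The condition \eqref{eq:induction} consists of finitely many strict inequalities. By Lemma \ref{lem:compact}, it holds at stage $k+1$ once $L_{k+1}$ is large enough.

Put $\rho=\sup_k\rho_k$ and $\bL=(L_1,L_2,\dots)$. Then $\|\rho-|df|\|_p\leq\eta$. A discrete path for the data $\rho$ and $\bL$ only uses jumps of order at most $k$, for some $k$. Since $\rho\geq\rho_k$, its cost is at least its cost for the data $\rho_k$ and $\bL_k$. So \eqref{eq:induction} gives
\[
f(b)-f(a)\leq D_{\rho,\bL}(a,b)+\eta\qquad\text{for all } a,b\in A.
\]

\vskip.3cm
\noindent\textbf{The approximation:} Let $\tilde f$ be the approximating function with data $(f,A,\rho,\bL)$. By Lemma \ref{lem:approx}, it belongs to $D^p(X)$, it extends continuously to $\Xb$, and $0\leq f-\tilde f\leq\eta$ on $A$. Thus $|d(f-\tilde f)|\leq\eta$ on $E_A$. On the remaining edges we have $|d(f-\tilde f)|\leq|df|+\rho$. Therefore
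\[
\|d(f-\tilde f)\|_p\leq\eta\,\#E_A+2\|df\|_{\ell^p(E\setminus E_A)}+\eta\leq\epsilon.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cont}]
Let $f\in D^p(X)\cap C(\Xb)$. After subtracting a constant, we may assume that $f=0$ on $\partial X$. For $t>0$, the function $f_t=f-\max\{-t,\min\{f,t\}\}$ has finite support, and $|d(f-f_t)|\leq\min\{|df|,2t\}$. By dominated convergence, $\|d(f-f_t)\|_p\to0$ as $t\to0$. So $f$ lies in the closure of the finitely supported functions. By Theorem \ref{thm:density}, so does every element of $D^p(X)$.
\end{proof}

\section{Proof of Vanishing}\label{sec:vanish}

\subsection{Preliminaries}
In this section $G$ is as in Theorem \ref{thm:main}, $X$ is a Cayley graph of $G$ for a finite generating set, and $Z=\partial X$. The action of $G$ on $X$ extends to an action on $\Xb$ by homeomorphisms.

By Bestvina and Mess \cite{bm}, $H^{k+1}(G;\Z G)$ is isomorphic to the reduced \v{C}ech cohomology group $\check H^k(Z;\Z)$. So $Z$ is connected, which means that $G$ is one-ended, and $\check H^1(Z;\Z)=0$. The latter group classifies maps to the circle up to homotopy. Hence
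\begin{equation}\label{eq:arg}
\text{every continuous map } Z\to\C\setminus\{0\}\text{ has a continuous argument.}
\end{equation}

We use the following published results. An action is called \emph{nontrivial} if it has no global fixed point. A subgroup \emph{fixes an arc} if it fixes every point of some nondegenerate arc.

\begin{enumerate}
\item[(G1)] (See \cite{gh}.) A one-ended hyperbolic group is finitely presented and contains a nonabelian free group. Each of its orbits in $Z$ is dense. Subgroups with no element of infinite order are finite, and their orders are bounded. An element $g$ of infinite order has fixed points $g^+,g^-\in Z$ such that $g^{\pm n}\xi\to g^\pm$ as $n\to\infty$ whenever $\xi\neq g^\mp$.
\item[(G2)] (Bestvina--Mess, Bowditch, Swarup \cite{bm,bow99,swarup}.) The boundary $Z$ of a one-ended hyperbolic group is locally connected, and $Z\setminus\{\xi\}$ is connected for every $\xi\in Z$.
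\item[(G3)] (Bowditch \cite{bow98}.) If a one-ended hyperbolic group splits over a two-ended subgroup, then $Z$ has a local cut point. That is, some $\xi\in Z$ has a connected open neighborhood $U$ such that $U\setminus\{\xi\}$ is disconnected.
\item[(G4)] (Levitt \cite[Theorem 1]{levitt}.) Let a finitely presented group act nontrivially by homeomorphisms on an $\R$-tree $T$, and suppose that no element maps an arc properly into itself. Then the group has a nontrivial isometric action on an $\R$-tree $T_0$, such that every subgroup fixing an arc in $T_0$ fixes an arc in $T$.
\item[(G5)] (Bestvina--Feighn \cite[Theorem 9.5]{bf}.) Let a finitely presented group have a nontrivial, minimal, stable, isometric action on an $\R$-tree which is not a line. Then it splits over an $H$-by-cyclic subgroup, where $H$ fixes an arc. Here \emph{stable} means that every arc contains a subarc all of whose nondegenerate subarcs have the same pointwise stabilizer.
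\end{enumerate}

A \emph{dendrite} is a compact, connected, locally connected metrizable space which contains no simple closed curve; see \cite[Chapter X]{nadler}. Any two points $a,b$ of a dendrite are joined by a unique arc $[a,b]$. A dendrite has a compatible geodesic metric \cite{bing}, and with this metric it is an $\R$-tree. Its cut points are exactly the interior points of arcs.

\begin{lemma}\label{lem:notree}
The group $G$ has no nontrivial isometric action on an $\R$-tree for which all subgroups fixing an arc are finite.
\end{lemma}

\begin{proof}
Suppose that there is such an action. Since $G$ is finitely generated, we may pass to the minimal invariant subtree. The action is stable, because the finite subgroups of $G$ have bounded order. The tree is not a line, since otherwise $G$ would be finite-by-solvable, contrary to (G1). By (G5), $G$ splits over a finite or a two-ended subgroup. As $G$ is one-ended, the subgroup is two-ended.

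Let $\xi$ and $U$ be as in (G3), and write $U\setminus\{\xi\}=U_1\cup U_2$ with disjoint nonempty open sets $U_1,U_2$. Both sets accumulate at $\xi$, since $U$ is connected. Choose a continuous function $\chi:Z\to[0,1]$ with compact support in $U$ and $\chi(\xi)=1$. The function $u=\chi1_{U_1}$ is continuous on $Z\setminus\{\xi\}$. At $\xi$ it has limit $1$ along $U_1$ and limit $0$ along $U_2$. So $e^{2\pi iu}$ is continuous on all of $Z$.

By \eqref{eq:arg}, there is a continuous $\theta:Z\to\R$ such that $\theta-u$ is integer valued. The set $Z\setminus\{\xi\}$ is connected by (G2), so $\theta-u$ is constant on it. This contradicts the continuity of $\theta$ at $\xi$.
\end{proof}

\subsection{The quotient of the boundary}
Let $\cA=D^2(X)\cap C(\Xb)$. This is a $G$-invariant algebra which contains the constants and is closed under taking positive parts. Declare two points of $Z$ to be equivalent if every function in $\cA$ takes the same value at both. Let $q:Z\to Y$ be the quotient map.

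The space $Y$ is Hausdorff and is a continuous image of $Z$. By (G2), it is therefore compact, connected, locally connected and metrizable. The group $G$ acts on $Y$ by homeomorphisms, and $q$ is equivariant. By the Stone--Weierstrass theorem, the functions on $Y$ induced by $\cA$ are dense in $C(Y)$.

The next fact is known from the work of Bourdon and Kleiner \cite{bk13,bk15}. We include the short proof.

\begin{lemma}\label{lem:fibers}
The fibers of $q$ are connected.
\end{lemma}

\begin{proof}
Suppose that a fiber is the union of two disjoint nonempty compact sets $K_1$ and $K_2$. Choose open neighborhoods $U_1,U_2\subset\Xb$ of these sets with $\sigma(U_1,U_2)>0$. The compact set $q(Z\setminus(U_1\cup U_2))$ does not contain the image of the fiber. So there is $f_0\in\cA$ with $f_0>0$ on $K_1\cup K_2$ and $f_0<0$ on $Z\setminus(U_1\cup U_2)$.

The set $\{f_0\geq0\}\setminus(U_1\cup U_2)$ is compact and disjoint from $Z$, so it consists of finitely many vertices. Redefine $\max\{f_0,0\}$ to be zero at these vertices. This gives $f\in\cA$ which is positive on $K_1\cup K_2$ and vanishes outside $U_1\cup U_2$.

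The function $f_1=f1_{U_1}$ is then continuous on $\Xb$. We have $|df_1|\leq|df|$ on every edge that does not join $U_1$ to $U_2$. An edge that does join them satisfies $\lambda^{|e|}\geq\sigma(U_1,U_2)$, so there are only finitely many such edges. Hence $f_1\in\cA$. But $f_1>0$ on $K_1$ and $f_1=0$ on $K_2$, which is impossible on a single fiber.
\end{proof}

The exponent $2$ enters through the following area estimate.

\begin{lemma}\label{lem:area}
Let $F=f_1+if_2$ with $f_1,f_2\in\cA$. There are continuous maps $F_n:Z\to\C$ which converge uniformly to $F|_Z$ and for which the area of $F_n(Z)$ tends to zero.
\end{lemma}

\begin{proof}
For each vertex $w$ with $|w|=n$, let $U_w=\{\xi\in Z:\sigma(\xi,w)<2\kappa\lambda^n\}$. These open sets cover $Z$ by \eqref{eq:floyd}. Take a partition of unity $(\psi_w)$ subordinate to this cover, and put
\[
F_n=\sum_{|w|=n}F(w)\psi_w.
\]
Since $F$ is uniformly continuous on $\Xb$, the maps $F_n$ converge uniformly to $F|_Z$.

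Let $N=N(4\kappa)$. If $U_w\cap U_{w'}\neq\emptyset$, then $d(w,w')\leq N$ by \eqref{eq:close}. Hence $F_n(U_w)$ lies in the closed disk with center $F(w)$ and radius
\[
r_w=\max\{|F(w')-F(w)|:d(w,w')\leq N\}.
\]
By the Cauchy--Schwarz inequality, $r_w^2$ is at most $N$ times the sum of $|df_1|^2+|df_2|^2$ over the edges in the ball of radius $N$ about $w$. Since $X$ has bounded degree, each edge lies in a bounded number of these balls. So the area of $F_n(Z)$ is at most
\[
\pi\sum_{|w|=n}r_w^2\leq C\sum_{|e|\geq n-N}\big(|df_1|(e)^2+|df_2|(e)^2\big),
\]
with $C$ independent of $n$. The right side tends to zero.
\end{proof}

\begin{lemma}\label{lem:dendrite}
The space $Y$ is a dendrite, possibly a single point.
\end{lemma}

\begin{proof}
It remains to exclude simple closed curves. Suppose that $S\subset Y$ is one, and let $\psi$ be a homeomorphism from $S$ onto the unit circle in $\C$. By the Tietze extension theorem and the density of $\cA$, there is $F=f_1+if_2$ with $f_1,f_2\in\cA$ and $|F-\psi\circ q|<1/4$ on $q^{-1}(S)$.

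By Lemma \ref{lem:area}, we can choose $n$ such that $|F_n-F|<1/4$ on $Z$ and such that $F_n(Z)$ omits some point $z_0$ with $|z_0|<1/4$. By \eqref{eq:arg}, the map $F_n-z_0$ has a continuous argument on $Z$. On $q^{-1}(S)$ we have
\[
\left|\frac{F_n-z_0}{\psi\circ q}-1\right|<\frac34,
\]
so this ratio has a continuous argument too. It follows that $\psi\circ q=e^{i\theta}$ for a continuous function $\theta:q^{-1}(S)\to\R$.

On each fiber of $q$, the function $\theta$ takes values in a coset of $2\pi\Z$. By Lemma \ref{lem:fibers}, it is constant there. Since $q^{-1}(S)\to S$ is a quotient map, $\theta$ descends to a continuous argument of $\psi$ on $S$. A homeomorphism onto the circle has no continuous argument, and we have reached a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first reduce the theorem to a statement about $Y$, and then check the assumptions of Levitt's theorem.

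\vskip.3cm
\noindent\textbf{Reduction to the quotient:} If $p\leq2$, then $D^p(X)\cap C(\Xb)\subset\cA$. By Corollary \ref{cor:cont}, it suffices to show that every function in $\cA$ is constant on $Z$. Equivalently, we must show that $Y$ is a single point. Suppose that it is not.

By Lemma \ref{lem:dendrite}, $Y$ is a nondegenerate dendrite. Equip it with a geodesic metric, and let $T$ be its set of cut points. This set is nonempty, convex and $G$-invariant. So $T$ is an $\R$-tree on which $G$ acts by homeomorphisms.

\vskip.3cm
\noindent\textbf{The action is nontrivial:} If $G$ fixes $y\in T$, then $q^{-1}(y)$ is a nonempty closed invariant subset of $Z$. By (G1) it is all of $Z$, contrary to our assumption on $Y$.

\vskip.3cm
\noindent\textbf{Subgroups fixing an arc are finite:} Let $g\in G$ have infinite order, and put $y^\pm=q(g^\pm)$. Both points are fixed by $g$. If $y\in Y\setminus\{y^+\}$, then no point of $q^{-1}(y)$ equals $g^+$. So (G1) gives
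\begin{equation}\label{eq:dynamics}
g^{-n}y\to y^-\qquad\text{for every } y\in Y\setminus\{y^+\}.
\end{equation}
In particular, $g$ fixes no point other than $y^+$ and $y^-$. A subgroup fixing an arc of $T$ thus has no element of infinite order, and it is finite by (G1).

\vskip.3cm
\noindent\textbf{No arc is mapped properly into itself:} Suppose that $g[a,b]\subsetneq[a,b]$ for some $g\in G$ and distinct $a,b\in T$. Then $g$ has infinite order. We claim that $g^{-n}y\to y^-$ for every $y\in T$.

If $y^+=y^-$, this follows from \eqref{eq:dynamics} and $gy^+=y^+$. If $y^+\neq y^-$, let $W$ be the component of $Y\setminus\{y^+\}$ which contains $y^-$. It is open and $g$-invariant. By \eqref{eq:dynamics}, every point of $Y\setminus\{y^+\}$ is moved into $W$ by some power of $g$, and so it already lies in $W$. Thus $Y\setminus\{y^+\}$ is connected, and $y^+\notin T$. The claim again follows from \eqref{eq:dynamics}.

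By the claim, the length of the arc $g^{-n}[a,b]=[g^{-n}a,g^{-n}b]$ tends to zero. This is impossible, because each of these arcs contains $[a,b]$.

\vskip.3cm
\noindent\textbf{Conclusion:} By (G4), the group $G$ has a nontrivial isometric action on an $\R$-tree for which all subgroups fixing an arc are finite. This contradicts Lemma \ref{lem:notree}. Hence $Y$ is a single point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:singer}]
Let $G=\pi_1(M)$. Since $\widetilde M$ is a contractible $n$-manifold, we have $H^k(G;\Z G)=H^k_c(\widetilde M;\Z)=0$ for $k<n$. As $n\geq3$, Theorem \ref{thm:main} gives $b_1^{(2)}(\widetilde M)=b_1^{(2)}(G)=0$. Poincar\'e duality for $L^2$-Betti numbers, applied to an orientable finite cover, gives $b_{n-1}^{(2)}(\widetilde M)=0$; see \cite[Theorem 1.35]{luck}. This proves (1).

The numbers $b_0^{(2)}$ and $b_n^{(2)}$ vanish because $G$ is infinite. So for $n=4$ only $b_2^{(2)}$ can be nonzero, and it equals $\chi(M)$ by the $L^2$ Euler--Poincar\'e formula. The signature of $M$ equals its $L^2$-signature, by \cite{atiyah} for smooth manifolds and by \cite{ls} for topological ones. The absolute value of the $L^2$-signature is at most $b_2^{(2)}(\widetilde M)$. This proves (2).

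Finally, the space of $L^2$ harmonic $1$-forms on $\widetilde M$ has von Neumann dimension $b_1^{(2)}(\widetilde M)$ by \cite{dod77}. A Hilbert module of dimension zero is trivial, which proves (3).
\end{proof}

\begin{remark}
The proofs of Lemmas \ref{lem:fibers}, \ref{lem:area} and \ref{lem:dendrite} do not use the group action. They apply to any hyperbolic graph of bounded degree whose boundary is connected, locally connected and satisfies \eqref{eq:arg}. Together with Theorem \ref{thm:density}, they show that on such a graph the functions whose boundary values factor through one fixed dendrite are dense in $D^2(X)$. The group is needed only to show that this dendrite is a point.
\end{remark}

\end{document}
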